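\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title{Runge Approximation by Constant Mean Curvature $n$-noids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\half}{\tfrac12}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}
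\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\id}{I}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{abstract}
This paper proves a Runge and Mittag-Leffler theorem for constant mean
curvature surfaces in $\bbR^3$ with Delaunay ends. On any compact Riemann
surface, such immersions approximate every locally given constant mean
curvature immersion whose spin structure extends, and finitely many of their
asymptotes can be prescribed exactly. Every closed embedded surface with mean
curvature greater than one is a limit of Alexandrov embedded examples.
\end{abstract}

\maketitle

\section*{Introduction}

An \emph{$n$-noid} is a conformal immersion into $\bbR^3$, with constant mean
curvature (CMC) $H=1$, of a compact Riemann surface with $n$ punctures, each
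end of which is asymptotic to a Delaunay surface.

Schmitt~\cite{sch} obtained a three-parameter family of trinoids from the
Dorfmeister-Pedit-Wu (DPW) construction~\cite{dpw}; see
also~\cite{skkr,krs}. His paper ends by asking for the construction and
classification of $n$-noids, in genus zero and in positive genus.

The Alexandrov embedded $n$-noids of genus zero with coplanar ends are
classified in~\cite{gks1,gks2}. Apart from examples with symmetry, the other
known $n$-noids come from perturbing spheres, minimal surfaces or previously
known CMC surfaces~\cite{kap,mp,mpp,bk,tra1,tra2,kle}. These constructions give
little control of shape or of conformal type. Mazzeo, Pacard and
Pollack~\cite{mpp} realize every punctured sphere, but in positive genus only a
family of conformal types of bounded codimension.

In this paper it is shown that $n$-noids are to CMC surfaces what rational
functions are to holomorphic functions. Let $X$ be any compact Riemann surface
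and let $f$ be a conformal CMC immersion defined near a compact domain
$K\subsetneq X$, possibly with some Delaunay ends in $K$. The main
theorem~\ref{thm:main} says that \emph{$f$ is a limit on $K$ of $n$-noids defined
on $X$ if and only if its spin structure extends to $X$}. This condition is
automatic when $X\setminus K$ is connected. The asymptotes of $f$ are kept
exactly. The new ends can be placed at the points of any sufficiently fine net
in $X\setminus K$; alternatively, they can all be made embedded. In particular:
\begin{itemize}
\item every compact Riemann surface is the compactification of an $n$-noid, for
all large $n$;
\item every compact CMC disk is a limit of $n$-noids of genus zero;
\item any finite set of Delaunay half-surfaces, with arbitrary necksizes, axes
and phases, occurs among the asymptotes of an $n$-noid on $X$.
\end{itemize}

The mechanism is that many small ends act on a surface like a pressure. A
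surface whose mean curvature $H$ is not constant can be approximated by
$n$-noids whose necksizes $\nu_p$ are distributed according to
\[
\sum_p\nu_p\,\delta_p\ \longrightarrow\ \frac{1}{\pi}(H-1)\,dA ,
\]
with unduloid ends where $H>1$ and nodoid ends where $H<1$
(theorem~\ref{thm:glue}). It follows that \emph{every closed embedded surface
with $H>1$ is a limit of Alexandrov embedded $n$-noids of the same genus}
(theorem~\ref{thm:alex}).

The proof uses the spinor form of the CMC equation~\cite{ks,kpp}. It is
semilinear and keeps the conformal structure fixed. A small end appears in it as
a pole of the spinor, and since $1/z$ is locally integrable, the number of poles
can tend to infinity while the spinor stays bounded outside the necks. Each end
is built by the DPW construction, with unitary monodromy. The ends are then
joined to the surface all at once by a fixed point argument.

The corresponding approximation theorem for minimal surfaces of finite total
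curvature is due to L\'opez~\cite{lop}; see also~\cite{pir,al}. Its proof rests on
the Weierstrass representation. We borrow several ideas. The potential for a
small end is, up to gauge, that of Traizet~\cite{tra2}. The asymptotic estimate
follows~\cite{sch,krs,rau}, and the matching of boundary data
follows~\cite{mp,mpp}. That many small holes produce a zeroth order term is the
principle of Cioranescu and Murat~\cite{cm}. The role of isothermic surfaces as
the degenerate case of a conformal constraint is known from~\cite{bpp}. The
correction of conformal type is a relative form of the argument of Garsia and
R\"uedy~\cite{gar,rue}.

The results concern large $n$, for which we give no explicit bound. They do not
classify the $n$-noids for a fixed $n$.

\subsection*{Outline of the paper}
\mbox{}

Section~\ref{sec:prelim} (Preliminary) fixes conventions for spinors and
relates them to the DPW construction.

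Section~\ref{sec:ends} (Small Delaunay ends) constructs CMC punctured disks
with half of their boundary data prescribed.

Section~\ref{sec:perturb} (Perturbations of a smooth immersion) solves the
spinor equation and the period problem in the presence of a weakly small error.

Section~\ref{sec:glue} (Trading mean curvature for ends) proves the gluing
theorem~\ref{thm:glue}.

Section~\ref{sec:noid} (Constructing $n$-noids) extends a CMC immersion
conformally over $X$ and deduces theorems~\ref{thm:main} and~\ref{thm:alex}.

\section{Preliminary}\label{sec:prelim}

\subsection{Delaunay ends}

The \emph{necksize} of a Delaunay surface is the radius of its smallest
parallel circle, counted positive for unduloids and the cylinder, and negative
for nodoids.

\begin{definition}\label{def:end}
A conformal CMC immersion $f$ of a punctured disk has a \emph{Delaunay end} if
there are a holomorphic coordinate $z$ centered at the puncture and a
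once-wrapped conformal parametrization $f^D:\bbC^*\to\bbR^3$ of a Delaunay
surface such that $f-f^D$, and all its derivatives with respect to $\log z$,
tend to $0$ as $z\to0$. The image of $f^D$ is the \emph{asymptote}.
\end{definition}

An end whose asymptote is an unduloid is embedded near the puncture.

\subsection{Spinors}

\begin{notation}
The quaternions are the matrices $\bbH=\bbR\id\oplus\,\mathrm{su}_2$, with
$\bar\alpha=\alpha^*$, and $\bbR^3=\im\bbH$. The standard basis of $\bbC^2$ is
$e_1,e_2$. For $\psi=(\psi_1,\psi_2)^t$ let
\begin{gather*}
\psi^\perp=\begin{pmatrix}-\bar\psi_2\\ \bar\psi_1\end{pmatrix},\qquad
\Theta(\psi)=\psi(\psi^\perp)^*=
\begin{pmatrix}-\psi_1\psi_2&\psi_1^2\\-\psi_2^2&\psi_1\psi_2\end{pmatrix},\\
\omega(\psi)=-i\bigl(\Theta(\psi)\,dz+\Theta(\psi)^*d\bar z\bigr),\qquad z=x+iy .
\end{gather*}
\end{notation}

We have $\Theta(g\psi)=g\Theta(\psi)g^{-1}$ for $g\in\mathrm{SL}_2(\bbC)$. For
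$\alpha\in\bbH$ we have $(\alpha\psi)^\perp=\alpha\psi^\perp$ and
$\omega(\alpha\psi)=\alpha\,\omega(\psi)\bar\alpha$.

On a Riemann surface, a \emph{spinor} is a section $\psi\sqrt{dz}$ of
$S\oplus S$, where $S$ is a spin bundle. Then $\omega(\psi)$ is a well-defined
$\bbR^3$-valued 1-form. Every conformal immersion $f$ satisfies
$df=\omega(\psi)$ for a unique spin structure and a nowhere zero spinor, unique
up to sign~\cite{ks}. The spin structure of a Delaunay end extends over the
puncture. Indeed, going once around the end, the lift to $\mathrm{SU}_2$ of the
rotation about the axis changes sign, and so does $\sqrt{dz/z}$.

\begin{lemma}\label{thm:spinor}
Let $\psi$ be nowhere zero, and define $U\in\bbH$ by
$\psi_{\bar z}=U\psi^\perp$. Then
\begin{equation}\label{eq:domega}
d\,\omega(\psi)=4\abs{\psi}^2\im U\;dx\wedge dy .
\end{equation}
If $U$ is real, a primitive $f$ of $\omega(\psi)$ is a conformal immersion with
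metric $\abs{\psi}^4\abs{dz}^2$ and mean curvature $2U/\abs{\psi}^2$. In this
case, for any $\bbH$-valued function $\alpha$,
\begin{equation}\label{eq:leibniz}
(\alpha\psi)_{\bar z}=\Bigl(U\alpha+
\frac{d\alpha\wedge df}{2\abs{\psi}^2dx\wedge dy}\Bigr)\psi^\perp .
\end{equation}
\end{lemma}

\begin{proof}
Write $\Theta=\Theta(\psi)$. Multiplying by a constant quaternion, assume
$\psi=e_1$ at the given point. There
$\Theta_{\bar z}-(\Theta_{\bar z})^*=2\im U$, which gives~\eqref{eq:domega}. For
real $U$,
\begin{equation}\label{eq:theta}
\Theta_{\bar z}=U\bigl(\psi^\perp(\psi^\perp)^*-\psi\psi^*\bigr),
\end{equation}
so $f_{z\bar z}=U\abs{\psi}^2N$, where $N=f_xf_y/\abs{\psi}^4$ is the unit
normal. Equation~\eqref{eq:leibniz} follows from
$f_x\psi^\perp=-i\abs{\psi}^2\psi$ and $f_y\psi^\perp=\abs{\psi}^2\psi$.
\end{proof}

Hence the equation for constant mean curvature $2h$ is
\begin{equation}\label{eq:cmc}
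\psi_{\bar z}=h\abs{\psi}^2\psi^\perp .
\end{equation}
Suppose that a continuous $\psi$ solves an equation $\psi_{\bar z}=R$, with $R$
bounded, on both sides of a circle. Then it solves it across the circle: the
difference between $\psi$ and the Cauchy transform of $R$ is holomorphic by
Morera's theorem. Continuous weak solutions of~\eqref{eq:cmc} are smooth.

\subsection{The DPW construction}

Loops are maps $\bbS^1\to\mathrm{SL}_2(\bbC)$ of Sobolev class $H^2$ in the
parameter $\lambda=e^{i\theta}$. A prime denotes $\partial/\partial\theta$, and
$\norm{\cdot}$ is the $H^2$ norm. We use the based form of the Iwasawa
factorization~\cite{ps,dpw}: every loop is uniquely a product $FB$, where $F$
is $\mathrm{SU}_2$-valued with $F(1)=\id$ and $B$ extends holomorphically to
$\abs{\lambda}<1$. The factors depend smoothly on the loop. Put
$\kappa=\lambda^{-1}(\lambda-1)^2$.

\begin{lemma}\label{thm:dpw}
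Let $s$ be a nowhere zero holomorphic map to $\bbC^2$, let
$h\in\bbR\setminus\{0\}$, and let $\Phi=FB$ solve
\begin{equation}\label{eq:potential}
d\Phi=\Phi\eta,\qquad \eta=-h\kappa\,\Theta(s)\,dz .
\end{equation}
Then $\psi=B|_{\lambda=0}\,s$ solves~\eqref{eq:cmc}, and $\omega(\psi)=df$ with
$f=-h^{-1}F'|_{\lambda=1}$.
\end{lemma}

\begin{proof}
The form $F^{-1}dF=B\eta B^{-1}-dB\,B^{-1}$ has a simple pole at $\lambda=0$ with
residue $-h\Theta\,dz$, where $\Theta=\Theta(\psi)$. It is skew-hermitian on
$\bbS^1$ and vanishes at $\lambda=1$. Hence
\[
F^{-1}dF=h(1-\lambda^{-1})\Theta\,dz-h(1-\lambda)\Theta^*d\bar z .
\]
Differentiating at $\lambda=1$ gives $df=\omega(\psi)$, so $U$ is real. The
$\lambda^{-1}$ term of the Maurer-Cartan equation is
$\Theta_{\bar z}=-h[\Theta,\Theta^*]$. By~\eqref{eq:theta} this says
$U=h\abs{\psi}^2$.
\end{proof}

We also use the DPW description of Delaunay surfaces~\cite{kms,sch}. Let
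\begin{equation}\label{eq:A}
A=-\begin{pmatrix}0&a\lambda^{-1}+b\\ b+a\lambda&0\end{pmatrix},\qquad
a,b\in\bbR,\quad a+b=\half,\quad 0<\abs{a}<b .
\end{equation}
If $w^A=F_0B_0$ and $h>0$, then $-h^{-1}F_0'|_{\lambda=1}$ is a once-wrapped
conformal parametrization by $w\in\bbC^*$ of a Delaunay surface with mean
curvature $2h$ and necksize $a/h$.

\section{Small Delaunay ends}\label{sec:ends}

\begin{notation}
$\calH$ is the Banach space of maps to $\bbC^2$ which are of class $C^{1/4}$ on
the closed unit disk and holomorphic inside. $\Pi_+$ and $\Pi_-$ are the
projections of $C^{1/4}(\bbS^1,\bbC^2)$ onto the nonnegative and the negative
Fourier modes. They are bounded. We identify the range of $\Pi_+$ with $\calH$,
and extend the elements of the range of $\Pi_-$ holomorphically to $\abs{z}>1$.
\end{notation}

\subsection{One end}

For $\gamma\in\bbR\setminus\{0\}$ and $\varphi\in\calH$, let
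\[
s(\varphi)=\varphi+\gamma\,\varphi(0)^\perp/z .
\]
This is the spinor of a minimal surface with a catenoid end. The following lemma
replaces the catenoid end by a Delaunay end.

\begin{lemma}\label{thm:end}
Let $\varphi_0\in\calH$ with $\varphi_0(0)\ne0$, and suppose $s(\varphi_0)$ has
no zeros in $0<\abs{z}\le1$. For $(\varphi,h)$ near $(\varphi_0,0)$ there is a
nowhere zero solution $\psi_{\varphi,h}$ of~\eqref{eq:cmc}, continuous on
$0<\abs{z}\le1$, such that $\omega(\psi_{\varphi,h})=df$ is exact and the
following hold.

(i) On each annulus $\rho\le\abs{z}\le1$, $\psi_{\varphi,h}$ depends smoothly on
$(\varphi,h)$ in $C^{1/4}$. Moreover $\psi_{\varphi,0}=s(\varphi)$ and
$\Pi_+\psi_{\varphi,h}=\varphi$.

(ii) For $h>0$, $f$ has a Delaunay end. Its necksize tends to
$2\gamma\abs{\varphi_0(0)}^2$ as $(\varphi,h)\to(\varphi_0,0)$.

(iii) If $\varphi_0$ is constant, then on a fixed punctured neighborhood of $0$
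the $C^1$ norm of $f-f^D$, in the metric $\abs{dz/z}$, tends to $0$ as
$(\varphi,h)\to(\varphi_0,0)$ with $h>0$.
\end{lemma}

\begin{proof}
After multiplying by an element of $\mathrm{SU}_2$ which depends smoothly on
$\varphi$, assume $\varphi(0)=re_1$ with $r>0$. Write
$s=s(\varphi)=(s_1,s_2)^t$.

\emph{Step 1: gauging to a Delaunay residue.}
We have $s_1=r+O(z)$ and $s_2=\gamma r/z+O(z)$. So $w=s_1/s_2$ is a coordinate
near $0$, and $s_2^2dz$ has no residue:
\[
s_2^2\,dz=\bigl(kw^{-2}+v(w)\bigr)dw,\qquad k=\gamma r^2 .
\]
Here $v$ is holomorphic on a disk in $w$ which is independent of $\varphi$. Let
$\norm{v}_\infty$ be its supremum there. For small $h$, define $a,b$ by
$a+b=\half$, $ab=hk$ and $\abs{a}<b$. Let $A$ be the matrix in~\eqref{eq:A}, and
let $m=b+a\lambda$. Put $g=g_1g_2g_3$, where
\[
g_1=\begin{pmatrix}w&-1\\1&0\end{pmatrix},\quad
g_2=\begin{pmatrix}w^{-1/2}&0\\0&w^{1/2}\end{pmatrix},\quad
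g_3=\frac{1}{\sqrt m}\begin{pmatrix}m&\half\\0&1\end{pmatrix}.
\]
The loop $g$ is holomorphic in $\abs{\lambda}\le1$. The gauge $g_1g_2$ takes the
potential~\eqref{eq:potential} to
\[
\begin{pmatrix}-\half&-hk\kappa\\-1&\half\end{pmatrix}\frac{dw}{w}
-h\kappa\,w\,v(w)\begin{pmatrix}0&1\\0&0\end{pmatrix}dw .
\]
Since $(b+a\lambda)(b+a\lambda^{-1})=\tfrac14+hk\kappa=:\mu^2$, we get
\[
g^{-1}\eta g+g^{-1}dg=A\,\frac{dw}{w}
-\frac{h\kappa}{m}\,w\,v(w)\begin{pmatrix}0&1\\0&0\end{pmatrix}dw .
\]

\emph{Step 2: a solution with unitary monodromy.}
On $\bbS^1$ the matrix $A$ is hermitian with eigenvalues $\pm\mu$, and
$\abs{\mu}\le3/5$ for small $h$. So $j+\ad A$ is invertible for $j\ge2$, with
inverse $O(1/j)$. The gauged potential has no $w^0dw$ term. The Frobenius method
therefore gives a solution $w^AP$ of the gauged equation, where $P$ is
holomorphic in $w$, depends smoothly on $(\varphi,h)$, and satisfies
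\begin{equation}\label{eq:P}
\norm{P-\id}\le C\abs{h}\,\norm{v}_\infty\abs{w}^2 .
\end{equation}
Define
\[
\Phi=u\,w^APg^{-1},\qquad
u=\frac{1}{\sqrt2}\begin{pmatrix}1&-1\\1&1\end{pmatrix}.
\]
This solves~\eqref{eq:potential} near $0$, and we continue it to
$0<\abs{z}\le1$ by that equation. For $h=0$ it is constant, and evaluating at
$w=1$ shows $\Phi=\id$.

The monodromy of $\Phi$ is $-ue^{2\pi iA}u^{-1}$, which is unitary. Since
$\mu(1)=\half$ and $\mu'(1)=0$, it equals $\id$ to first order at $\lambda=1$.
Hence $B$, $\psi$ and $f$ in lemma~\ref{thm:dpw} are single-valued. On closed
annuli $B$ is $C^1$ in $z$ and depends smoothly on $(\varphi,h)$. So
$\psi=B|_{\lambda=0}\,s$ depends smoothly on $(\varphi,h)$ in $C^{1/4}$. It
equals $s$ when $h=0$, and $\omega(s)$ is exact because the residue of
$\Theta(s)$ is hermitian.

\emph{Step 3: asymptotics.}
Let $h>0$ and $w^A=F_0B_0$. The loop $F_0^{-1}AF_0=B_0AB_0^{-1}$ is hermitian on
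$\bbS^1$ and has at most a simple pole at $\lambda=0$. So it is a Laurent
polynomial of degree one, bounded uniformly in $w$ and $h$. As in
lemma~\ref{thm:dpw}, its polar part determines $F_0^{-1}dF_0$. It follows
inductively that
\[
F_0^{-1}dF_0\quad\text{and}\quad
dB_0\,B_0^{-1}=F_0^{-1}AF_0\,\frac{dw}{w}-F_0^{-1}dF_0
\]
are Laurent polynomials which are uniformly bounded, with all derivatives, in
the coordinate $\log w$.

Since $F_0$ is unitary and equals $\id$ at $w=1$, differentiating its equation
twice in $\theta$ gives $\norm{F_0}\le C(1+\abs{\log w})^2$. Likewise
$\norm{w^{\pm A}}\le C(1+\abs{\log w})^2\abs{w}^{-3/5}$ for $\abs{\arg w}\le\pi$.
Hence $\norm{B_0^{\pm1}}\le C\abs{w}^{-3/4}$. By~\eqref{eq:P},
\[
B_0PB_0^{-1}=\id+O\bigl(h\norm{v}_\infty\abs{w}^{1/2}\bigr),
\]
and the same estimate holds for all derivatives in $\log w$. It passes to the
unitary factor $F_1$ of $B_0PB_0^{-1}$. The unitary factor of $\Phi$ is
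$uF_0F_1u^{-1}$. So, with $f^D=-h^{-1}uF_0'(1)u^{-1}$,
\[
f-f^D=-h^{-1}uF_1'(1)u^{-1}=O\bigl(\norm{v}_\infty\abs{w}^{1/2}\bigr),
\]
with all derivatives, uniformly in $h$. The necksize of $f^D$ is $a/h=k/b$, which
gives (ii). For constant $\varphi$ we have $v=0$, which gives (iii).

\emph{Step 4: normalization.}
The smooth map $\varphi\mapsto\Pi_+\psi$ is the identity for $h=0$. Inverting it
by the implicit function theorem, we can reparametrize the family so that
$\Pi_+\psi_{\varphi,h}=\varphi$.
\end{proof}

\subsection{Cells}

The gluing uses only the following properties.

\begin{definition}\label{def:cell}
A \emph{cell of sign $\sigma=\pm1$} is a family $\psi_{\varphi,h}$ of nowhere
zero solutions of~\eqref{eq:cmc}, for $(\varphi,h)$ near $(e_1,0)$, on the closed
unit disk minus a fixed finite set of interior points, such that:
\begin{enumerate}
\item $\omega(\psi_{\varphi,h})$ is exact, and the ends are Delaunay for $h>0$;
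\item $\Pi_+\psi_{\varphi,h}=\varphi$, and $\Pi_-\psi_{\varphi,h}$ depends
continuously on $(\varphi,h)$;
\item $\psi_{e_1,0}$ is a rational function $s_\sigma$ with no zeros or poles in
$\abs{z}\ge1$, and $s_\sigma=e_1+\sigma e_2/z+O(z^{-2})$ at infinity.
\end{enumerate}
\end{definition}

Lemma~\ref{thm:end} with $\gamma=\pm1$ and $\varphi_0=e_1$ gives a cell of sign
$+1$ with one unduloid end, and a cell of sign $-1$ with one nodoid end. Two
unduloid ends close together can imitate a nodoid end.

\begin{lemma}\label{thm:pair}
There is a cell of sign $-1$ with two unduloid ends.
\end{lemma}

\begin{proof}
Let $d=3/8$, $c=3/2$ and $a_\pm=-\tfrac13(e_1\pm2e_2)$. Put
\[
s=e_1+\frac{c\,a_+^\perp}{z-d}+\frac{c\,a_-^\perp}{z+d}
=\frac{1}{z^2-9/64}\begin{pmatrix}z^2+39/64\\-z\end{pmatrix}.
\]
This function has no zeros and satisfies (3) with $\sigma=-1$. The constant term
of its Laurent series at $\pm d$ is $e_1\pm2a_\mp^\perp=a_\pm$. So
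lemma~\ref{thm:end} applies, after rescaling, on the disks $D_\pm$ of radius
$1/8$ about $\pm d$, with $\gamma=8c>0$ and with $h/8$ in place of $h$. Let
$\Gamma_\pm(\psi,h)$ be the $\Pi_-$ part of the solution on $D_\pm$ whose
$\Pi_+$ part is that of $\psi|_{\partial D_\pm}$.

Let $W$ be the closed unit disk minus the interiors of $D_\pm$, and let $T$ be the
Cauchy transform over $W$. Consider in $C^{1/4}(W)$ the equation
\[
\psi=\varphi+T\bigl(h\abs{\psi}^2\psi^\perp\bigr)
+\Gamma_+(\psi,h)+\Gamma_-(\psi,h).
\]
For $(\varphi,h)=(e_1,0)$ it is solved by $s$. Its linearization there is the
identity minus an operator of finite rank. An element of the kernel has the form
$\sum c\,b_\pm^\perp/(z\mp d)$ with $b_\pm=\pm2b_\mp^\perp$. Then $b_+=4b_+$, so
the kernel is trivial. The implicit function theorem gives a solution depending
smoothly on $(\varphi,h)$.

The term $T(\cdots)$ is holomorphic off $W$ and vanishes at infinity. Hence
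$\Pi_+\psi=\varphi$ on the unit circle, and $\Pi_-\psi=\Gamma_\pm$ on
$\partial D_\pm$. So $\psi$ continues into $D_\pm$ by the solutions of
lemma~\ref{thm:end}, and $\omega(\psi)$ has no periods.
\end{proof}

If $\alpha\in\bbH\setminus\{0\}$ and $\varphi$ is near $\alpha e_1$, then
\begin{equation}\label{eq:rotate}
\alpha\,\psi_{\alpha^{-1}\varphi,\ \abs{\alpha}^2h}
\end{equation}
solves~\eqref{eq:cmc} and has $\Pi_+$ part $\varphi$. Thus a cell can be based at
any nonzero vector $\alpha e_1$.

\section{Perturbations of a smooth immersion}\label{sec:perturb}

In this section and the next, $X$ is a compact Riemann surface, $Z\subset X$ is a
finite set, possibly empty, and $\Sigma=X\setminus Z$. We fix a smooth conformal
immersion $f_0:\Sigma\to\bbR^3$ whose mean curvature $H$ equals $1$ near $Z$, and
which has Delaunay ends there. The metric of $f_0$ is used for all norms, and to
regard $\dbar\psi$ and $\psi^\perp$ as sections of the same bundle. The spinor
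$\psi_0$ of $f_0$ then satisfies $\abs{\psi_0}=1$ and
\[
\dbar\psi_0=\bigl(\half\abs{\psi_0}^2+V_0\bigr)\psi_0^\perp,\qquad
V_0=\half(H-1).
\]

\begin{definition}\label{def:flex}
Let $Q\,dz^2=\langle (f_0)_{zz},N\rangle dz^2$ be the Hopf differential. The
immersion $f_0$ is \emph{flexible} if there is an open disk $D_0\subset\Sigma$ on
which $H$ is nowhere $1$ and $f_0$ is not isothermic. The latter means that no
holomorphic $q\not\equiv0$ on $D_0$ satisfies $\im(q\bar Q)\equiv0$.
\end{definition}

We assume that $f_0$ is flexible.

\subsection{The linearized equation}

\begin{notation}
Let $t\ge0$ be a smooth function on $\Sigma$ equal to $-\log\abs{z}$ on each end,
in the coordinate of definition~\ref{def:end}. For $M>0$ let
\[
\calX=e^{-Mt}(W^{1,2}\cap W^{1,4}),\qquad \calY=e^{-Mt}(L^2\cap L^4).
\]
Choose smooth bounded closed 1-forms $\theta_1,\dots,\theta_l$ representing a
basis of $H^1(\Sigma;\bbR)$, and put
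\[
\Per\Psi=\Bigl(\int_\Sigma\bigl(\omega(\Psi)-df_0\bigr)\wedge\theta_j\Bigr)_j
\in\bbR^{3l}.
\]
Fix a smooth compactly supported function $\varrho\ge0$ with
$\varrho\not\equiv0$. For $Y\in\im\bbH$ put
\[
\calN(\Psi,Y)=\bigl(\half\abs{\Psi}^2+\varrho Y\bigr)\Psi^\perp .
\]
\end{notation}

The parameter $Y$ is auxiliary. In the end it will vanish by Stokes' theorem.

\begin{lemma}\label{thm:linear}
There are $M>0$ and real functions $V_1,\dots,V_m\in C_c^\infty(D_0)$ with the
following property. Write $V_\tau=V_0+\sum\tau_iV_i$ and $\Psi=\psi_0+\phi$. The
smooth map
\[
(\phi,\tau,Y)\longmapsto
\bigl(\dbar\Psi-\calN(\Psi,Y)-V_\tau\Psi^\perp,\ \Per\Psi\bigr)
\]
from $\calX\times\bbR^m\times\im\bbH$ to $\calY\times\bbR^{3l}$ has a surjective
derivative at $0$, with finite-dimensional kernel.
\end{lemma}

\begin{proof}
Write $f=f_0$ and $\phi=\alpha\psi_0$, with $\alpha$ quaternion-valued. Let $V$ be
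the variation of $V_\tau$. By~\eqref{eq:leibniz}, the derivative of the first
component is $\half(L\alpha-2V-2\varrho Y)\psi_0^\perp$, where
\[
L\alpha=\frac{d\alpha\wedge df}{dA}-2\re\alpha .
\]
The variation of $\omega(\Psi)$ is $\alpha\,df+df\,\bar\alpha$.

\emph{Step 1: $L$ is Fredholm.}
On each end, the coefficients of $L$ converge to those of the same operator on a
Delaunay surface. Conjugate $\alpha$ by the rotation about the axis through the
angle $\arg z$. The model operator then has coefficients which depend only on
$t$, periodically. Each Fourier mode in $\arg z$ gives a periodic system of
ordinary differential equations. So the model and its adjoint have only
countably many Floquet multipliers.

For $M$ outside a countable set, the Fourier-Laplace transform along the period
therefore inverts the model $e^{-Mt}W^{1,2}\to e^{-Mt}L^2$ on the whole cylinder.
Patching these inverses with an interior parametrix shows that $L$ is Fredholm
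between the corresponding spaces on $\Sigma$. This is the standard argument for
periodic ends~\cite{tau}. By uniform local elliptic estimates,
$L:\calX\to\calY$ is Fredholm too.

\emph{Step 2: the cokernel.}
Allow $V$ to range over all of $C_c^\infty(D_0)$. By step 1 the range is closed
and has finite codimension. It suffices to show that its annihilator is trivial,
for then finitely many $V_i$ are enough.

An element of the annihilator consists of a locally integrable function
$\beta:\Sigma\to\bbH$ and vectors $v_j\in\im\bbH$. With $\theta=\sum v_j\theta_j$
it satisfies
\[
\int\re\bigl((L\alpha-2V-2\varrho Y)\beta\bigr)dA
+\int\re\bigl((\alpha\,df+df\,\bar\alpha)\wedge\theta\bigr)=0 .
\]
The second integral equals $2\int\re(\alpha\,df\wedge\theta)$. Integrating by
parts for compactly supported $\alpha$, and varying $V$ and $Y$, we obtain
\begin{equation}\label{eq:adjoint}
df\wedge(d\beta+2\theta)=2\re\beta\,dA,\qquad
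\re\beta|_{D_0}=0,\qquad \int\varrho\im\beta\,dA=0 .
\end{equation}
By ellipticity $\beta$ is smooth.

On $D_0$ the form $\vartheta=d\beta+2\theta$ is closed and $\bbR^3$-valued, and
$df\wedge\vartheta=0$. The last equation reads
$\vartheta(\partial_y)=-N\vartheta(\partial_x)$, so $\vartheta$ is tangential and
anticonformal. Writing the metric as $e^{2u}\abs{dz}^2$, we thus have
$\vartheta=\re(q\,e^{-2u}f_{\bar z}\,dz)$ for some complex function $q$. Since
$(e^{-2u}f_{\bar z})_{\bar z}=e^{-2u}\bar QN$, closedness means
$q_{\bar z}=0$ and $\im(q\bar Q)=0$. By flexibility, $\vartheta=0$ on $D_0$.

On any disk in $\Sigma$ write $\theta=d\chi$ with $\chi$ imaginary, and put
$\beta_1=\beta+2\chi$. The first equation of~\eqref{eq:adjoint} becomes
$L\bar\beta_1=0$. Imaginary constants solve this equation. It has the unique
continuation property, by the similarity principle, because
$\phi=\bar\beta_1\psi_0$ satisfies $\abs{\dbar\phi}\le C\abs{\phi}$. So the set of
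points near which $\beta_1$ is an imaginary constant is open and closed. It
contains $D_0$, so it is all of $\Sigma$.

Hence $\theta=-\half d\beta$ is exact, and all $v_j$ vanish. Then $\beta$ is an
imaginary constant, which is zero by the last equation of~\eqref{eq:adjoint}.
\end{proof}

\subsection{Weakly small errors}

The errors produced by the ends will be bounded but not small.

\begin{lemma}\label{thm:weak}
Fix a compact set $\Sigma_1\subset\Sigma$ and $C_0>0$. Let $\calB$ be the set of
measurable sections $E$ supported in $\Sigma_1$ with $\abs{E}\le C_0$, in the
weak-$*$ topology. There are a compact convex neighborhood $\calK$ of $0$ in
$\calB\times\bbR^{3l}$ and a map $(E,e)\mapsto(\Psi,\tau,Y)$ on $\calK$ such that
\begin{equation}\label{eq:weak}
\dbar\Psi=\calN(\Psi,Y)+V_\tau\Psi^\perp+E,\qquad \Per\Psi=e .
\end{equation}
The map sends $0$ to $(\psi_0,0,0)$, and it is continuous when $\Psi$ is measured
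by the $C^{1/2}$ norm of $e^{Mt}(\Psi-\psi_0)$.
\end{lemma}

\begin{proof}
Patch Cauchy transforms by a partition of unity. This gives linear operators $T$
and $R$, with values supported in a fixed compact set, such that
$\dbar TE=E+RE$. Both map $L^\infty$ boundedly to $W^{1,p}$ for every finite $p$.
Hence both are continuous from $\calB$ to $C^{1/2}$.

Put $\Psi=\psi_0+TE+\phi$. Then~\eqref{eq:weak} becomes
\[
\dbar(\psi_0+\phi)+RE=\calN(\Psi,Y)+V_\tau\Psi^\perp,\qquad\Per\Psi=e .
\]
This is a smooth equation for $(\phi,\tau,Y)$, with parameters $TE$, $RE$ and
$e$. By lemma~\ref{thm:linear} and the implicit function theorem it has a
solution depending continuously on the parameters, provided
\[
\norm{TE}_{C^{1/2}}+\norm{RE}_{C^{1/2}}+\abs{e}\le\eps_1
\]
for a small $\eps_1>0$. This inequality defines $\calK$. Finally,
$\calX\subset e^{-Mt}C^{1/2}$.
\end{proof}

\section{Trading mean curvature for ends}\label{sec:glue}

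An \emph{$\eps$-net} in a relatively compact open set $O\subset\Sigma$ is a subset
$\calP\subset O$ whose points are at mutual distance at least $\eps$, and such
that each point of $O$ is within $2\eps$ of $\calP$.

\begin{theorem}[Gluing theorem]\label{thm:glue}
Let $f_0$ be flexible, and let $O$ be a relatively compact open subset of
$\Sigma$ containing $\supp(H-1)$. For all small $\eps$ and every $\eps$-net
$\calP$ in $O$ there is an $n$-noid $f:\Sigma\setminus\calP\to\bbR^3$ with the
following properties. The limits are taken as $\eps\to0$ and are uniform in
$\calP$.

(i) At each point of $Z$, $f-f_0$ tends to zero with all derivatives. In
particular $f$ and $f_0$ have the same asymptotes there.

(ii) There are disjoint disks $D_p\subset O$ about the points $p\in\calP$, of
radius $O(\eps^2)$, outside of which $f-f_0\to0$ uniformly. On
$\Sigma\setminus O$, also $df-df_0\to0$ uniformly.

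(iii) The necksizes satisfy $\sum_p\nu_p\delta_p\to\pi^{-1}(H-1)\,dA$ weakly.

There is also an $n$-noid satisfying (i) and (ii) which has one or two ends in
each $D_p$, all asymptotic to unduloids, and no other ends outside $Z$.
\end{theorem}

\begin{proof}
Choose a cell of each sign. For the first assertion take the cells with one end,
and for the last take the negative cell from lemma~\ref{thm:pair}.

For $p\in\calP$ choose a holomorphic coordinate $z$ centered at $p$ in which the
metric is $(1+O(\abs{z}))\abs{dz}^2$, uniformly in $p$. The disks
$B_p=\{\abs{z}<\eps/3\}$ are disjoint. They lie, together with $O$, in a fixed
compact set $\Sigma_1$. There are $O(\eps^{-2})$ of them. Let $\chi_p$ be a cutoff
function supported in $B_p$ and equal to $1$ on $\abs{z}\le\eps/6$, with
$\abs{d\chi_p}\le C/\eps$.

In steps 1--3, $(\Psi,\tau,Y)$ is any triple in a small fixed neighborhood of
$(\psi_0,0,0)$, in the norm of lemma~\ref{thm:weak}. All estimates are uniform on
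this neighborhood.

\emph{Step 1: the sizes of the ends.}
Partition $O$ into sets $O_p$ by assigning each point to a nearest point of
$\calP$. Put
\[
c_p=\frac1\pi\int_{O_p}V_\tau\,dA=O(\eps^2).
\]
If $O_p$ meets the support of some $V_i$ with $i\ge1$, then it lies in a fixed
compact subset of $D_0$. There $V_\tau$ has a fixed sign, so $c_p$ is nonzero and
its sign does not depend on $\tau$. Otherwise $c_p$ is independent of $\tau$. If
it is zero, replace it by a positive number smaller than $\eps^3$ and than
$\eps$ times the distance from $p$ to $\Sigma\setminus O$. This replacement
occurs whenever $B_p\not\subset O$, for small $\eps$.

Let $r_p=\abs{c_p}$ and $D_p=\{\abs{z}\le r_p\}$, and let
$\Omega=\Sigma\setminus\bigcup D_p$.

\emph{Step 2: inserting the cells.}
In the coordinate at $p$, write $\Psi(p)=\alpha_pe_1$ with $\alpha_p\in\bbH$, and
put $\zeta=z/r_p$. The function $\Psi_p(\zeta)=\Psi(r_p\zeta)$ on
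$\abs{\zeta}=1$ is within $Cr_p^{1/2}$ of $\alpha_pe_1$ in $C^{1/4}$. Take the
cell whose sign $\sigma$ is that of $c_p$, based at $\alpha_pe_1$ as
in~\eqref{eq:rotate}. Let $\psi_p(\zeta)$ be its member with $h=r_p/2$ and
$\Pi_+\psi_p=\Pi_+\Psi_p$. As a function of $z$ it solves~\eqref{eq:cmc} with
$h=\half$.

Let $S_p=\Pi_-\psi_p-\Pi_-\Psi_p$, extended holomorphically to $\abs{\zeta}\ge1$.
By definition~\ref{def:cell} and the Schwarz lemma,
\begin{equation}\label{eq:S}
S_p=\alpha_p\bigl(s_\sigma(\zeta)-e_1\bigr)+\frac{o(1)}{\abs{\zeta}}
=\frac{c_p\Psi(p)^\perp}{z}+o\Bigl(\frac{r_p}{\abs{z}}\Bigr)
+O\Bigl(\frac{r_p^2}{\abs{z}^2}\Bigr),
\end{equation}
where $o(1)\to0$ as $\eps\to0$. In particular $\abs{S_p}\le Cr_p/\abs{z}$. Define
\[
\psi=\Psi+\sum_p\chi_pS_p\ \text{ on }\Omega,\qquad
\psi=\psi_p\ \text{ on }D_p .
\]
Then $\psi$ is continuous across each $\partial D_p$, and uniformly bounded on
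$\Omega$. It is nowhere zero. Indeed, where $\chi_p=1$ in $\Omega$ it equals
$\alpha_ps_\sigma(\zeta)+o(1)$, and elsewhere in $\Omega$ it equals
$\Psi+O(\eps)$.

\emph{Step 3: the errors.}
Put
\[
E'=1_\Omega\bigl(\calN(\psi,Y)-\calN(\Psi,Y)\bigr)
-\sum_p(\dbar\chi_p)S_p-V_\tau\Psi^\perp .
\]
This is supported in $\Sigma_1$. Since $r_p=O(\eps^2)$, it is bounded by a
constant $C_0$ independent of $\eps$. We claim that $E'\to0$ weakly.

The first term has $L^1$ norm at most
$C\sum_p\int_{B_p}r_p/\abs{z}=O(\eps)$. For the second term we use
$-\int z^{-1}(\chi_p)_{\bar z}\,dx\,dy=\pi$ and~\eqref{eq:S}. Paired with a smooth
test section $\xi$, the summand at $p$ gives
\[
\pi c_p\langle\Psi(p)^\perp,\xi(p)\rangle+o(\eps^2).
\]
By the choice of $c_p$, this equals
$\int_{O_p}V_\tau\langle\Psi^\perp,\xi\rangle dA+o(\eps^2)$. Summing over $p$
cancels the third term up to $o(1)$, which proves the claim.

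For the periods, modify $\theta_j$ so that it vanishes on the disks $D_p$. To do
this, take its primitive on $B_p$ which vanishes at $p$, multiply by a cutoff
equal to $1$ on $D_p$ and supported in $\abs{z}\le2r_p$, and subtract the
differential. The resulting closed forms $\tilde\theta_j$ are cohomologous to
$\theta_j$ and uniformly bounded. Put
\[
e'=\Per\Psi-\Bigl(\int_\Omega\bigl(\omega(\psi)-df_0\bigr)
\wedge\tilde\theta_j\Bigr)_j .
\]
The two integrands differ by $O(\eps)$ in $L^1$, so $e'=O(\eps)$.

\emph{Step 4: a fixed point.}
Apply lemma~\ref{thm:weak} with this $\Sigma_1$ and $C_0$. Shrink $\calK$ so that
its image lies in the neighborhood used above. We obtain a map
\[
(E,e)\longmapsto(\Psi,\tau,Y)\longmapsto(E',e').
\]
For fixed $\eps$ it is continuous. Indeed, $r_p$ is positive and continuous in
$\tau$, and $\Psi$ varies continuously in $C^{1/2}$. So $\Psi_p$ varies
continuously in $C^{1/4}$, and $E'$ varies continuously in $L^1$.

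By step 3, for small $\eps$ the map sends $\calK$ into any given neighborhood of
$0$, and in particular into $\calK$. By the Schauder-Tychonoff theorem it has a
fixed point. As $\eps\to0$ the fixed points tend to $0$, so $\Psi\to\psi_0$ and
$\tau\to0$.

\emph{Step 5: closing the surface.}
At a fixed point, \eqref{eq:weak} and the definition of $E'$ give
$\dbar\psi=\calN(\psi,Y)$ on $\Omega$. By~\eqref{eq:domega},
$d\,\omega(\psi)=4\varrho\abs{\psi}^2Y\,dA$ there, and $\omega(\psi)$ is closed in
the cells. Its periods around the ends of the cells vanish. So do its periods
around $Z$, because $\omega(\psi)-df_0$ is closed and decays there. Stokes'
theorem gives $Y\int_\Omega\varrho\abs{\psi}^2dA=0$, so $Y=0$. Hence $\psi$ is a
smooth solution of~\eqref{eq:cmc} with $h=\half$ away from the punctures.

The closed form $\omega(\psi)-df_0$ on $\Omega$ has no period around any
$\partial D_p$, so it extends to a closed form on $\Sigma$. It decays
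exponentially at $Z$, so it defines a class in $H^1_c(\Sigma;\bbR^3)$. The
equation $e=e'$ says that this class pairs to zero with every $\tilde\theta_j$.
By Poincar\'e duality it vanishes. Thus $\omega(\psi)-df_0=du$ on $\Omega$, where
$u\to0$ at $Z$. If $Z$ is empty, normalize $u$ to vanish at some point.

The map $f=f_0+u$ continues into the cells, since $\omega(\psi)$ is exact there.
It is an $n$-noid, and (i) follows from elliptic regularity.

On $\Omega$ the form $du$ is uniformly bounded and tends to $0$ in $L^1$. On
$\Sigma\setminus O$ we have $\chi_pS_p=O(\eps)$, by the replacement in step 1, so
there $e^{Mt}du\to0$ uniformly. Extend $u$ over the disks $D_p$ with uniformly
bounded Lipschitz constant. The Arzel\`a-Ascoli theorem then gives $u\to0$
uniformly, which proves (ii).

For cells with one end, lemma~\ref{thm:end}(ii) gives $\nu_p=2c_p(1+o(1))$. This
proves (iii).
\end{proof}

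\section{Constructing $n$-noids}\label{sec:noid}

The construction has two steps.

1. Extend the given CMC immersion over $X$ as a flexible conformal immersion,
with no condition on its mean curvature (lemma~\ref{thm:extend}).

2. Trade the excess mean curvature for ends by the gluing
theorem~\ref{thm:glue}.

\begin{notation}\label{not:data}
$X$ is a compact Riemann surface. $K\subsetneq X$ is a finite union of disjoint
compact domains with smooth boundary, and $Z$ is a finite subset of the interior
of $K$. Either set may be empty. The map $f$ is a conformal immersion with
$H=1$, defined on a neighborhood of $K$ with $Z$ removed, and with Delaunay ends
at $Z$. Closeness on $K\setminus Z$ is measured in the metric of $f$.

The spin structure of $f$ extends over $Z$. We call $f$ \emph{admissible} if it
extends further to $X$.
\end{notation}

If $X\setminus K$ is connected, then every $f$ is admissible. In that case
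$H^2(X,K;\bbZ_2)\to H^2(X;\bbZ_2)$ is injective, so
$H^1(X;\bbZ_2)\to H^1(K;\bbZ_2)$ is onto.

\subsection{Conformal extension}

We use the following form of the Nash-Kuiper step~\cite{nash,kui}; see
also~\cite{cds}. Let $f_1$ be a smooth immersion of a surface into $\bbR^3$. Let
$a$ be a smooth function with compact support in a chart, and let $\ell$ be a
linear function in that chart. Then $f_1$ can be changed on $\supp a$ to a smooth
immersion whose metric is uniformly as close as we like to
$\abs{df_1}^2+a^2d\ell^2$. The new immersion is given by an explicit corrugation
formula. So if $f_1$ and $a$ depend smoothly on a parameter in a compact set,
the new immersion can be chosen to do so too.

\begin{lemma}\label{thm:extend}
Let $f$ be admissible. Then there are flexible conformal immersions
$f_0:X\setminus Z\to\bbR^3$ which have $H=1$ near $K$, have Delaunay ends at $Z$
with the asymptotes of $f$, and are arbitrarily $C^1$ close to $f$ on
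$K\setminus Z$.
\end{lemma}

\begin{proof}
\emph{Step 1: a smooth extension.}
Take a flat round disk in $\bbR^3$ and two disjoint caps of it, cut off by chords
whose directions differ by $45^\circ$. Bend each cap gently and isometrically
about lines parallel to its chord, so that $\abs{H}<1$. In the flat coordinate,
$Q$ is real and nonzero on one open set, and imaginary and nonzero on another. A
holomorphic $q$ with $\im(q\bar Q)\equiv0$ is therefore both a real and an
imaginary constant. So this disk is not isothermic.

Parametrize it conformally by a small closed disk $K_1\subset X\setminus K$. Fix
a spin structure on $X$ extending that of $f$. The spinors given near $K$ and
near $K_1$ extend to a nowhere zero spinor on $X\setminus Z$, since $S\oplus S$
has real rank $4$. Its form $\omega$ is a formal immersion. By the Smale-Hirsch
theorem~\cite{hir} there is a smooth immersion $f_1$ of $X\setminus Z$ which
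agrees with the given conformal immersions on an open neighborhood $W$ of
$K\cup K_1$. We may assume $\overline W\ne X$.

\emph{Step 2: a family of almost conformal immersions.}
Let $Z'$ consist of $Z$ and three points of $K_1$. A nonzero meromorphic
quadratic differential cannot vanish on an open set. So there is a linear family
$\mu_\xi$, $\xi\in\bbR^d$, of smooth Beltrami differentials supported in
$X\setminus\overline W$ which gives local coordinates at the base point of the
Teichm\"uller space of $(X,Z')$; see~\cite{hub}.

Let $g_\xi$ be a smooth family of metrics on $X\setminus Z$ with Beltrami
coefficient $\mu_\xi$, equal to $\abs{df_1}^2$ on $W$. Choose a cutoff $\chi$ which
vanishes on a neighborhood $W'$ of $K\cup K_1$ and equals $1$ near $X\setminus W$.
For a large constant $\Lambda$,
\[
(1+\Lambda\chi^2)g_\xi-\abs{df_1}^2=\chi^2k_\xi ,
\]
where $k_\xi$ is a smooth family of metrics, equal to $\Lambda\abs{df_1}^2$ on
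$W$. For $\abs{\xi}\le r$ with $r$ small, a partition of unity writes $k_\xi$ on
$\supp\chi$ as a finite sum $\sum b_i^2d\ell_i^2$. Here the $b_i$ are smooth,
compactly supported in charts, and depend smoothly on $\xi$~\cite{nash}.

Apply the Nash-Kuiper step successively with $a=\chi b_i$. For any $\eps>0$ we
obtain a continuous family of smooth immersions $f_\xi$, $\abs{\xi}\le r$, equal
to $f_1$ on $W'$, whose Beltrami coefficients $\tilde\mu_\xi$ satisfy
$\norm{\tilde\mu_\xi-\mu_\xi}_\infty<\eps$.

\emph{Step 3: the exact conformal type.}
As $\eps\to0$, the continuous map $\xi\mapsto[\tilde\mu_\xi]$ into Teichm\"uller
space converges uniformly to the coordinate map $\xi\mapsto[\mu_\xi]$. By
Brouwer's theorem it takes the value $[0]$ when $\eps$ is small. For such a $\xi$
there is a diffeomorphism $G$ of $X$ with Beltrami coefficient $\tilde\mu_\xi$
which fixes $Z'$ and is homotopic to the identity relative to $Z'$. Then
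$f_0=f_\xi\circ G^{-1}$ is conformal.

As $r$ and $\eps$ tend to $0$, the dilatation of $G$ tends to $1$. By compactness
of quasiconformal maps, $G$ converges uniformly to the identity. It is
holomorphic on $W'$, so it converges with all derivatives near $K$. At a point
of $Z$ this gives $G(z)=z(1+o(1))$, uniformly. Hence $f_0$ has $H=1$ near $K$, has
the asymptotes of $f$, and converges to $f$ in $C^1$ on $K\setminus Z$. It is
flexible, with $D_0$ the interior of $G(K_1)$.
\end{proof}

\subsection{Main theorem}

\begin{theorem}\label{thm:main}
Let $X$, $K$, $Z$ and $f$ be as in notation~\ref{not:data}. Then $f$ is a $C^1$
limit on $K\setminus Z$ of $n$-noids on $X$, whose punctures in $K$ are the
points of $Z$, if and only if $f$ is admissible. If $f$ is admissible, then for
every $\delta>0$ the following hold.

(i) Fix a metric on $X$. For all small $\eps$ and every $\eps$-net $\calP$ in
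$X\setminus K$, there is an $n$-noid
\[
\tilde f:X\setminus(Z\cup\calP)\to\bbR^3
\]
which is $\delta$-close to $f$ in $C^1$ on $K\setminus Z$, and has exactly the
asymptotes of $f$ at $Z$.

(ii) There is an $n$-noid on $X$ with the same two properties, all of whose ends
outside $Z$ are embedded and asymptotic to unduloids.
\end{theorem}

\begin{proof}
The spin structure of an $n$-noid extends to $X$, and $C^1$ close immersions have
the same spin structure. So admissibility is necessary.

Conversely, take $f_0$ from lemma~\ref{thm:extend}, within $\delta/2$ of $f$, and
apply theorem~\ref{thm:glue} with $O=X\setminus K$. An $\eps$-net for the fixed
metric is separated and dense, for the metric of $f_0$, at scales comparable to
$\eps$. This changes only the constants in the proof of that theorem.
\end{proof}

\begin{corollary}\label{thm:cor}
Let $X$ be a compact Riemann surface.

(i) For all sufficiently large $n$ there is an $n$-noid whose conformal
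compactification is $X$. There are also $n$-noids on $X$ with all ends embedded.

(ii) Given distinct points $z_1,\dots,z_m\in X$ and arbitrary Delaunay
half-surfaces with $H=1$ in $\bbR^3$, there is an $n$-noid on $X$ whose end at
$z_i$ is asymptotic to the $i$-th half-surface.

(iii) Every CMC immersion of a neighborhood of the closed unit disk is a $C^1$
limit on that disk of $n$-noids of genus zero with embedded ends.
\end{corollary}

\begin{proof}
For (i) take $K$ empty. Any set lying between a maximal $2\eps$-separated set and
a maximal $\eps$-separated set containing it is an $\eps$-net. So arbitrarily
fine nets of every large cardinality exist. For (ii) let $K$ be a union of small
disks about the $z_i$, on which $f$ parametrizes the given ends. For (iii)
uniformize a slightly larger disk and take $X=\bbC\cup\{\infty\}$. In each case
$X\setminus K$ is connected.
\end{proof}

Thus the inequalities on the necksizes in~\cite{sch} place no restriction on a
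given set of ends once further ends are allowed.

\subsection{Alexandrov embedded $n$-noids}

An $n$-noid is \emph{Alexandrov embedded} if its ends are embedded and it extends
to a proper immersion of a three-manifold which it bounds on its mean convex
side.

\begin{theorem}\label{thm:alex}
Let $f_0:X\to\bbR^3$ be a closed surface which bounds an immersed compact
three-manifold, and suppose $H>1$ for the inward normal. Then there is a
sequence of Alexandrov embedded $n$-noids of the genus of $X$ which converge to
$f_0$ uniformly outside disks about their punctures, of total area tending to
zero. Their necksizes satisfy $\sum\nu_p\delta_p\to\pi^{-1}(H-1)\,dA$. If $f_0$ is
flexible, they have the conformal structure of $f_0$.
\end{theorem}

\begin{proof}
We first reduce to the flexible case by a small smooth perturbation. We may
assume there is a point, with conformal coordinate $z$, at which $Q(0)>0$. If
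$f_0$ is isothermic on a small disk about it, then $\arg Q$ is harmonic there. A
normal displacement by $\eps_1\im(z^3\bar z)$, cut off away from $0$, changes $Q$
by $-3i\eps_1\abs{z}^2+O(\abs{z}^3)$. So it changes $\Delta\arg Q(0)$, and we can
make this number nonzero.

Apply theorem~\ref{thm:glue} with $Z$ empty and $O=X$. All $c_p$ are positive.
Fix a large $R$. By~\eqref{eq:S}, outside the disks $\abs{z}<Rr_p$ we have
$\abs{df-df_0}\le C/R+o(1)$.

On $0<\abs{z}\le3Rr_p$, the rescaled immersion $f/r_p$ is $o(1)$-close in $C^1$ to
its asymptote. Near the puncture this is lemma~\ref{thm:end}(iii). On the
remaining compact annulus in $\zeta$, both converge to the catenoid with spinor
$\alpha_ps_{+1}$, by lemma~\ref{thm:end}(i) and~\eqref{eq:S}. The rescaled
asymptote is an unduloid with necksize close to $2$. So this part of $f$ is an
embedded normal graph over it.

For small $\eps$, the plane of the parallel circle $\abs{\zeta}=2R$ of the
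unduloid therefore cuts this part of $f$ transversally in one closed curve. The
planar disk spanning the curve, together with the end beyond it, bounds an
embedded solid tube. The catenoid end points along $-N$, so the tube lies on the
outer side of the disk.

Replace each end by its planar disk. The result is a closed Lipschitz surface
which is uniformly close to $f_0$, with tangent planes within $C/R+o(1)$ of those
of $f_0$. For large $R$ it is a small normal graph over $f_0$, so it bounds an
immersed copy of the given three-manifold. Attaching the solid tubes along the
disks gives the three-manifold bounded by $f$.
\end{proof}

For the round sphere of radius $r<1$, the sum of the necksizes tends to
$4r(1-r)$. This is at most $1$, and each smaller value is taken at two radii.
Compare the bound $\nu_1+\nu_2+\nu_3\le1$ for trinoids, and the pair of trinoids
with a central neck and a central bulge, in~\cite{sch}.

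\section{Open questions}

1. For a given compact Riemann surface, find the least $n$ for which it carries
an $n$-noid. Is this number bounded in terms of the genus?

2. Are the $n$-noids of theorem~\ref{thm:alex} nondegenerate?

3. Can the small ends be closed up, so that every compact CMC disk becomes a
limit of closed CMC surfaces?

4. Prove the analog of theorem~\ref{thm:main} in hyperbolic space for $H>1$.

5. Classify the $n$-noids for a fixed $n\ge4$.

\end{document}
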